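\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\Vol}{\operatorname{Vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title{On sharp volume comparison for gradient shrinking Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a complete gradient shrinking Ricci soliton the integral of
$(4\pi\tau)^{-n/2}e^{-d^2(x,\cdot)/4\tau}$ is at most $1$, for every center $x$ and every scale $\tau$, with equality only on Euclidean space. We also show that a geodesic ball about a minimum point of the potential has at most three times the Euclidean volume, in all dimensions, and that Bishop's inequality holds with constant $1$ after averaging over the center. The first inequality extends to all complete ancient Ricci flows, with no curvature bound. In particular, complete gradient steady solitons have at most Euclidean volume growth.
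\end{abstract}
\maketitle

\section{The results}

A {\it gradient shrinking Ricci soliton}, or {\it shrinker}, is a complete connected Riemannian manifold $(M^n,g)$, $n\ge 2$, together with a smooth function $f$ such that
\begin{equation}\label{sol}
Rc+\nabla^2 f=\tfrac12 g .
\end{equation}
By an identity of Hamilton \cite{Ha}, we may and always do add a constant to $f$ so that
\begin{equation}\label{norm}
R+|\nabla f|^2=f,
\end{equation}
where $R$ is the scalar curvature. The model is the {\it Gaussian shrinker}, flat $\mathbb R^n$ with $f=|x|^2/4$.

Cao and Zhou \cite{CZ}, with a contribution of Munteanu \cite{Mu}, proved that on a noncompact shrinker $\Vol(B_x(r))\le Cr^n$ for large $r$, where $C$ depends on the shrinker. They regarded this as a counterpart of Bishop's inequality $\Vol(B_x(r))\le\omega_nr^n$ for $Rc\ge0$, where $\omega_n$ is the volume of the unit ball of $\mathbb R^n$. Our aim is to obtain comparison theorems with the Euclidean constant itself. For $x,y\in M$ and $\tau>0$ write
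$$d=d(x,y),\qquad G_\tau=G_\tau(d)=(4\pi\tau)^{-\frac n2}e^{-\frac{d^2}{4\tau}},\qquad h=f(y)-f(x)-\frac{d^2}{4}.$$

\begin{theorem}\label{A}
Let $(M^n,g,f)$ be a shrinker. Then, for all $x\in M$ and $\tau>0$,
\begin{equation}\label{gauss}
\int_M (4\pi\tau)^{-\frac n2}e^{-\frac{d^2(x,y)}{4\tau}}\,dV(y)\le 1 .
\end{equation}
Equality holds for some pair $(x,\tau)$ if and only if the shrinker is Gaussian. More generally, for every real $\beta\le \frac1{2\tau}$,
\begin{equation}\label{tilt}
\int_M G_\tau\, e^{-\beta h}\,dV(y)\le e^{\beta^2\tau f(x)} .
\end{equation}
\end{theorem}

\begin{remark}
On the Gaussian shrinker $h=\frac12\langle x,y-x\rangle$, and \eqref{tilt} is an equality for all $x,\tau,\beta$. When $Rc\ge0$, \eqref{gauss} follows from Bishop's theorem, but the Ricci curvature of a shrinker may change sign. Wang and Wang \cite{WW} proved the analogue of \eqref{gauss} with $f(y)$ in place of $d^2/4$, and deduced that the asymptotic volume ratio is at most $1$. This bound is the limit $\tau\to\infty$ of \eqref{gauss}. In the opposite limit, Gaussian volume integrals have been used by Flaim, Hupp and Sturm \cite{FHS} to study scalar curvature.
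\end{remark}

\begin{theorem}\label{B}
Let $(M^n,g,f)$ be a shrinker and let $r>0$.

{\rm (a)} If $f(x)\le n/2$, in particular if $x$ is a minimum point of $f$, then
$$\Vol(B_x(r))\le 3\,\omega_nr^n .$$

{\rm (b)} For every $x\in M$,
$$\Vol(B_x(r))\le \min\Big\{3+\sqrt{f(x)/n},\ \sqrt{\pi(n+1)}\Big\}\,\omega_nr^n .$$

{\rm (c)} Let $\nu$ be the probability measure proportional to $e^{-f}dV$. Then
$$\int_M\Vol(B_x(r))\,d\nu(x)\le\omega_nr^n ,$$
with equality if and only if the shrinker is Gaussian.
\end{theorem}

\begin{remark}
Haslhofer and M\"uller \cite{HM} showed that at a minimum point of $f$ the constant of Cao and Zhou can be taken to depend only on $n$. Munteanu and Wang \cite{MW} obtained the bound $c(n)e^{f(x)}r^n$, and Cheng, Ribeiro and Zhou \cite{CRZ} the bound $e^{f(x)-\inf R}\omega_nr^n$. The dimensional constant which the latter gives at a minimum point is $e^{n/2}\omega_n$, and (a) replaces $e^{n/2}$ by $3$. For arbitrary centers, Li and Wang \cite{LW}, extending work of Bamler \cite{Ba}, proved the bound $C(n)e^{\mathcal N}r^n$, where $C(n)$ is unspecified and $\mathcal N\le0$ is a pointed Nash entropy. Their factor $e^{\mathcal N}$ has no counterpart here.
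\end{remark}

\begin{remark}
The constants in Theorem \ref{A} and Theorem \ref{B}(c) are optimal, and the one in Theorem \ref{B}(a) is optimal up to a factor of at most $3$. The natural stronger statement is that $\Vol(B_x(r))\le\omega_nr^n$ for each individual ball. We have not been able to prove or disprove it.
\end{remark}

Inequality \eqref{gauss} does not require self-similarity. We call a smooth solution of $\partial_tg=-2Rc$ on a connected manifold {\it complete} if each $g(t)$ is complete. No bound on the curvature is assumed.

\begin{theorem}\label{C}
Let $(M^n,g(t))$, $0\le t\le T$, be a complete Ricci flow with $R\ge0$. Then the metric $g(T)$ satisfies \eqref{gauss} for all $x\in M$ and $0<\tau\le 2T$.
\end{theorem}

\begin{corollary}\label{D}
Let $(M^n,g)$ be a time slice of a complete ancient Ricci flow, for instance a complete gradient steady Ricci soliton. Then \eqref{gauss} holds for all $x$ and $\tau$, and for all $x\in M$ and $r>0$,
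$$\Vol(B_x(r))\le\sqrt{\pi(n+1)}\;\omega_nr^n .$$
\end{corollary}

\begin{remark}
Upper volume bounds for closed Ricci flows, with non-explicit constants, are due to Q.~S.~Zhang \cite{Zq}, Chen and Wang \cite{CW}, and Bamler \cite{Ba}. For an arbitrary complete gradient steady soliton, the best earlier bound we know is $\Vol(B_x(r))\le ce^{a\sqrt r}$, due to Munteanu and Sesum \cite{MS}. Euclidean upper bounds were known under additional hypotheses on the potential or the curvature, or for singularity models; see the survey \cite[Section 3]{CMZ}.
\end{remark}

\section{Laplacian comparison with the Jacobian term}

In this section we record a form of the Laplacian comparison theorem which retains the Jacobian of the exponential map. After integration this term has a favorable sign when there is more volume than in Euclidean space. This will allow us to apply the maximum principle in the center $x$.

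Let $(M^n,g)$ be complete, and let $U_x\subset T_xM$ be the open star-shaped set bounded by the tangent cut locus. For $y=\exp_xv$ with $v\in U_x$, define $w=w(x,y)$ by
$$dV(y)=e^{w}\,dv .$$
Put $D=d^2/2$ and $\phi_\pm=\max\{\pm\phi,0\}$. A superscript $x$ or $y$ indicates the variable in which an operator acts. We shall often use the elementary inequalities
\begin{equation}\label{elem}
w_-e^w\le e^{-1},\qquad we^w\ge e^w-1 .
\end{equation}
Since $w$ is locally bounded above, the first one shows that $w$ is locally integrable.

\begin{lemma}\label{comp}
Suppose $y$ is not in the cut locus of $x$, and let $\gamma:[0,d]\to M$ be the unit speed minimizing geodesic from $x$ to $y$. Then $w(x,y)=w(y,x)$, and
\begin{align}
\Delta^yD&\le n-w-\int_0^d s\,Rc(\dot\gamma,\dot\gamma)\,ds,\label{cy}\\
\Delta^xD&\le n-w-\int_0^d (d-s)\,Rc(\dot\gamma,\dot\gamma)\,ds.\label{cx}
\end{align}
\end{lemma}

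\begin{proof}
In a parallel orthonormal frame normal to $\gamma$, let $J_0,J_1$ be the Jacobi matrices with $J_0(0)=J_1(d)=0$ and $J_0'(0)=-J_1'(d)=I$. The Wronskian $J_1^TJ_0'-(J_1')^TJ_0$ is constant, so $J_1(0)^T=J_0(d)$. Taking determinants gives the symmetry of $w$.

Let $w(s)=w(x,\gamma(s))$, so that $\Delta^yd=(n-1)/s+w'$ along $\gamma$. The Riccati inequality for $\Delta^yd$ reads
$$w''+\frac2sw'+\frac{(w')^2}{n-1}\le-Rc(\dot\gamma,\dot\gamma).$$
Hence $(sw)''\le-sRc(\dot\gamma,\dot\gamma)$, and
\begin{equation}\label{ric}
(sw)'\le-\int_0^s t\,Rc(\dot\gamma,\dot\gamma)\,dt .
\end{equation}
As $\Delta^yD=n+sw'$, this proves \eqref{cy}. Reversing $\gamma$ gives \eqref{cx}.
\end{proof}

The function $D$ is locally semiconcave on $M\times M$, so its distributional Hessian is a measure whose singular part is nonpositive. The cut locus is closed and has measure zero. Therefore \eqref{cy} and \eqref{cx} hold across the cut locus in the sense of distributions, and they can be tested against nonnegative Lipschitz functions with compact support.

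Now let $(M^n,g,f)$ be a shrinker and put $\Delta_f=\Delta-\langle\nabla f,\nabla\,\cdot\,\rangle$. From \eqref{sol} and \eqref{norm},
\begin{equation}\label{tr}
\Delta f=\frac n2-R,\qquad \Delta_ff=\frac n2-f .
\end{equation}
We use the following known results.

\begin{lemma}\label{known}
{\rm (i) (Chen \cite{Ch})} Shrinkers and complete ancient Ricci flows have $R\ge0$.

{\rm (ii) (Pigola, Rimoldi and Setti \cite{PRS})} A shrinker with $R\equiv0$ is Gaussian.

{\rm (iii) (Cao and Zhou \cite{CZ})} On a shrinker, $f$ is proper and $\int_M(1+f)e^{-f}dV<\infty$.
\end{lemma}

In particular $0\le R\le f$ and $|\nabla f|^2\le f$. Moreover $f$ attains its minimum, which is at most $n/2$ by \eqref{tr}. The first and third estimates of the next lemma are essentially contained in \cite{MW,CRZ}.

\begin{lemma}
On a shrinker,
\begin{gather}
\Delta_f^yD\le n-w-h-\frac{d^2}2,\label{fy}\\
\Delta_f^xD\le n-w+h,\label{fx}\\
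w\le f(x),\qquad -d\sqrt{f(x)}-\frac{d^2}4\le h\le d\sqrt{f(x)} .\label{rough}
\end{gather}
\end{lemma}

\begin{proof}
Write $f(s)=f(\gamma(s))$. Since $Rc(\dot\gamma,\dot\gamma)=\frac12-f''$,
$$-\int_0^st\,Rc(\dot\gamma,\dot\gamma)\,dt=sf'(s)-f(s)+f(x)-\frac{s^2}4 .$$
Taking $s=d$ in this identity turns \eqref{cy} into \eqref{fy}, and \eqref{fx} follows by exchanging $x$ and $y$. Since $sf'\le s^2/4+f$, \eqref{ric} gives $(sw)'\le f(x)$, so $w\le f(x)$. The bounds on $h$ follow from $|\sqrt{f(y)}-\sqrt{f(x)}|\le d/2$.
\end{proof}

\section{The Gaussian volume of shrinking solitons}

In this section we prove Theorem \ref{A}. The logarithm of the ratio of the two sides of \eqref{tilt} turns out to satisfy a linear parabolic inequality, in which the parameters play the role of time.

For $|\beta|<\alpha$ put $k=\alpha+\beta$, $\lambda=\alpha\beta/k$, and
$$\Phi=e^{-\alpha d^2/4-\beta f(y)},\qquad \Lambda(x,\alpha,\beta)=\log\int_M\Phi\,dV(y),$$
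$$L(x,\alpha,\beta)=\Lambda-\frac n2\log\frac{4\pi}k+\lambda f(x).$$
With $\tau=1/k$ we have
\begin{equation}\label{L}
\int_MG_\tau e^{-\beta h}\,dV(y)=e^{L+\beta^2\tau f(x)} .
\end{equation}
The range $|\beta|<\alpha$ corresponds exactly to $\tau>0$, $\beta<\frac1{2\tau}$. So our task is to show that $L\le0$.

By \eqref{rough}, volumes grow polynomially and $\Phi$ has Gaussian decay in $y$, locally uniformly in $(x,\alpha,\beta)$. Thus all the integrals below converge. Write $E[\phi]=e^{-\Lambda}\int_M\phi\,\Phi\,dV(y)$. For each $x$, the gradient $\nabla^xD=-v$ is continuous at $x$ for almost every $y$. Dominated convergence then shows that $\Lambda$ is $C^1$ in all its variables, with $\nabla\Lambda=\frac\alpha2E[v]$. Subscripts $\alpha,\beta$ denote partial derivatives.

\begin{lemma}\label{key}
For fixed $\alpha,\beta$ we have, in the sense of distributions on $M$,
\begin{equation}\label{pde}
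\Delta_fL+\xi_1L_\alpha+\xi_2L_\beta\ge\frac{\alpha^2}kL+\frac{\alpha-\beta}k(1-\beta)^2E[R],
\end{equation}
where
$$\xi_1=\frac{\alpha^2}k(2\alpha-\beta+1),\qquad \xi_2=\frac\beta k(\alpha^2-\alpha\beta+\beta^2-\beta).$$
\end{lemma}

\begin{proof}
Put $W=E[w]$, $N=|\nabla\Lambda|^2-\lambda^2f(x)$, $P=E[d^2/4]$ and $Q=E[f(y)]$. Since $P=-\Lambda_\alpha$ and $Q=-\Lambda_\beta$,
\begin{equation}\label{PQ}
P=\frac n{2k}+\frac{\beta^2}{k^2}f(x)-L_\alpha,\qquad Q=\frac n{2k}+\frac{\alpha^2}{k^2}f(x)-L_\beta .
\end{equation}
We derive two upper bounds and one lower bound for $W$.

First fix $x$, and consider the vector field $X=\Phi\,(\frac\alpha2\nabla^yD+(1-\beta)\nabla f)$ in the variable $y$. By \eqref{norm} and \eqref{tr},
$$\Phi^{-1}\operatorname{div}X=\frac\alpha2\Delta_f^yD+\frac n2(1-\beta)-\frac{\alpha^2d^2}4-\beta(1-\beta)f(y)-(1-\beta)^2R(y).$$
Insert \eqref{fy} and integrate against cutoff functions which exhaust $M$. Since $|X|$ is integrable,
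$$0\le\frac\alpha2\big(n-W+f(x)-Q-P\big)+\frac n2(1-\beta)-\alpha^2P-\beta(1-\beta)Q-(1-\beta)^2E[R].$$
When \eqref{PQ} is substituted, the multiples of $n$ and of $f(x)$ cancel, leaving
\begin{equation}\label{I}
\frac\alpha2W\le\Big(\alpha^2+\frac\alpha2\Big)L_\alpha+\Big(\frac\alpha2+\beta-\beta^2\Big)L_\beta-(1-\beta)^2E[R].
\end{equation}

Second, \eqref{fx} gives $\Delta_f^x\Phi\ge\Phi\,\big(\alpha^2d^2/4-\frac\alpha2(n-w+h)\big)$ for each $y$. Integrating in $y$ and dividing by the positive $C^1$ function $e^\Lambda$, we get
$$\Delta_f\Lambda+|\nabla\Lambda|^2\ge\alpha^2P-\frac\alpha2\big(n-W+Q-f(x)-P\big)$$
in the sense of distributions. By \eqref{tr}, $\Delta_f\Lambda=\Delta_fL-\lambda(\frac n2-f(x))$. Together with \eqref{PQ} this yields
\begin{equation}\label{II}
\frac\alpha2W\le\Delta_fL+N+\Big(\alpha^2+\frac\alpha2\Big)L_\alpha-\frac\alpha2L_\beta .
\end{equation}

Third, let $\phi=\Lambda-\log\Phi-w-\frac k4|v-E[v]|^2$. Then
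$$E[e^\phi]=\int_{U_x}e^{-\frac k4|v-E[v]|^2}dv\le\Big(\frac{4\pi}k\Big)^{n/2}.$$
We have $\frac14E\big[|v-E[v]|^2\big]=P-\alpha^{-2}|\nabla\Lambda|^2$. So Jensen's inequality $E[\phi]\le\log E[e^\phi]$ gives
$$W\ge\Lambda-\frac n2\log\frac{4\pi}k+\beta(Q-P)+\frac k{\alpha^2}|\nabla\Lambda|^2,$$
which by \eqref{PQ} is the same as
\begin{equation}\label{III}
W\ge L+\beta(L_\alpha-L_\beta)+\frac k{\alpha^2}N .
\end{equation}

Finally, multiply \eqref{I} by $(\alpha-\beta)/k>0$ and add \eqref{II}. The left side becomes $\frac{\alpha^2}kW$, which we bound from below by \eqref{III}. The terms $N$ cancel, and what remains is \eqref{pde}.
\end{proof}

Next we show that the integral curves of $(\xi_1,\xi_2)$ lead to the scale $\tau=0$.

\begin{lemma}\label{ode}
Let $(\alpha(s),\beta(s))$, $0\le s<s^*$, be a maximal solution of $\dot\alpha=\xi_1$, $\dot\beta=\xi_2$ in the region $|\beta|<\alpha$. Then $s^*<\infty$, $k\to\infty$ as $s\to s^*$, and $c=\beta^2/k$ remains bounded.
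\end{lemma}

\begin{proof}
Let $q=\beta/\alpha$. A direct computation gives
$$\dot q=-(\alpha-\beta+1)q,\qquad \dot c=c(c-1),\qquad\dot\alpha\ge\alpha^2/2 .$$
So $|q|$ does not increase, and $\alpha$ tends to infinity in finite time, as does $k=\alpha(1+q)$. Moreover,
$$\frac d{ds}\log(1-q^2)=\frac{2q^2(\alpha(1-q)+1)}{1-q^2}\ge\frac{2\alpha q^2}{1+q}=2c .$$
Hence $c/(1-q^2)$ does not increase.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Follow the curve of Lemma \ref{ode} from an arbitrary initial point, and write $L(x,s)=L(x,\alpha(s),\beta(s))$. By Lemma \ref{key},
\begin{equation}\label{par}
(\partial_s+\Delta_f)L\ge\frac{\alpha^2}kL .
\end{equation}

We first control $L$ at infinity and near $s^*$. By \eqref{rough} and $\beta<k/2$,
$$-\beta h\le|\beta|\,d\sqrt{f(x)}+\frac{kd^2}8\le4cf(x)+\frac{3kd^2}{16},$$
and therefore
\begin{equation}\label{dom}
G_\tau e^{w-\beta h}\le(4\pi\tau)^{-\frac n2}e^{-\frac{|v|^2}{16\tau}}e^{(4c+1)f(x)} .
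\end{equation}
Integrating over $U_x$ and using \eqref{L}, we find that $L\le C(1+f)$ on $M\times[0,s^*)$.

Suppose next that $x_i\to x_\infty$ and $s_i\to s^*$. Since $c=\beta^2\tau$ is bounded, we may pass to a subsequence along which $\beta\sqrt\tau$ converges to some $b\in\mathbb R$. Substitute $v=\sqrt\tau z$ in \eqref{L}, using an orthonormal frame near $x_\infty$. For fixed $z$ we have $w\to0$ and $\beta h\to b\langle\nabla f(x_\infty),z\rangle$. By \eqref{dom} and dominated convergence,
\begin{equation}\label{lim}
L(x_i,s_i)\to b^2\big(|\nabla f|^2-f\big)(x_\infty)=-b^2R(x_\infty)\le0 .
\end{equation}

Let $\psi=e^{-ns}(1+f)^2$. Since
$$\Delta_f(1+f)^2=(1+f)(n-2f)+2|\nabla f|^2\le n(1+f)^2,$$
we have $(\partial_s+\Delta_f)\psi\le0$. Assume that $L(\cdot,0)$ is positive somewhere. For small $\varepsilon>0$, the function $u=L-\varepsilon\psi$ then has a positive supremum. By the bound $L\le C(1+f)$, the properness of $f$ and \eqref{lim}, the supremum is attained at some $(x_1,s_1)\in M\times[0,s^*)$. At this point $L>0$ and $\partial_su\le0$. By \eqref{par},
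$$\Delta_fu\ge\frac{\alpha^2}kL-\partial_su\qquad\text{on }M\times\{s_1\},$$
and the right side is continuous and positive at $x_1$. Thus $u(\cdot,s_1)$ is a strict weak subsolution near an interior maximum, contradicting the strong maximum principle.

Hence $L\le0$. This proves \eqref{tilt} for $\beta<\frac1{2\tau}$, and Fatou's lemma gives the endpoint. The case $\beta=0$ is \eqref{gauss}.

If equality holds in \eqref{gauss} at $(x_1,\tau)$, then $L$ attains its maximum $0$ at $(x_1,1/\tau,0)$, so $L_\alpha=L_\beta=0$ there. If $E[R]$ were positive at this point, \eqref{pde} would again make $L$ a strict subsolution near a maximum. So $R\equiv0$, and the shrinker is Gaussian by Lemma \ref{known}. The converse is clear.
\end{proof}

\section{Volume of geodesic balls}

In this section we pass from Gaussian integrals to balls and prove Theorem \ref{B}. We begin with a direct consequence of \eqref{gauss}. Taking $\tau=r^2/(2n)$ and using Stirling's bound, we get
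\begin{equation}\label{cheb}
\frac{\Vol(B_x(r))}{\omega_nr^n}\le\Gamma\Big(\frac n2+1\Big)\Big(\frac{2e}n\Big)^{n/2}\le\sqrt{\pi n}\,e^{\frac1{6n}}\le\sqrt{\pi(n+1)} .
\end{equation}
To remove the factor $\sqrt n$ we need a substitute for the Bishop--Gromov monotonicity.

Fix $x$. For a function $\phi$ of $y$ put
$$S_\phi(r)=r^{n-1}\int_{\{\theta\in S^{n-1}:\ r\theta\in U_x\}}\phi\,e^w\,d\theta ,$$
the integrand being evaluated at $\exp_x(r\theta)$. Let
$$V(r)=\Vol(B_x(r)),\qquad A=S_1,\qquad F=rA-nV,\qquad\chi(r)=\int_{B_x(r)}R\,dV .$$
Then $V$ is locally Lipschitz and $V'=A$ almost everywhere. As in \cite{CZ} we integrate the trace of \eqref{sol}, but over geodesic balls instead of sublevel sets of $f$.

\begin{lemma}
In the sense of distributions on $(0,\infty)$,
\begin{equation}\label{F}
F'+\frac r2F\le-S_{w+h}-r\chi .
\end{equation}
Consequently $\Theta(r)=V(r)/(\omega_nr^n)$ satisfies, for almost every $r$,
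\begin{equation}\label{mono}
\Theta'(r)\le\frac1{\omega_nr^{n+1}}\int_{B_x(r)}e^{\frac{d^2-r^2}4}(w+h)_-\,dV .
\end{equation}
\end{lemma}

\begin{proof}
Let $0\le\eta\in C_c^\infty(0,\infty)$ and $\zeta(r)=\int_r^\infty s\eta(s)\,ds$. The distribution $\Delta^yD$ applied to $\eta(d)$ equals $-\int_0^\infty\eta'\,rA\,dr$. Since $\nabla\zeta(d)=-\eta(d)\nabla^yD$, we also have
$$\int_M\eta(d)\langle\nabla f,\nabla^yD\rangle\,dV=\int_M\zeta(d)\Delta f\,dV=\int_0^\infty r\eta\Big(\frac n2V-\chi\Big)dr .$$
Testing \eqref{fy} against $\eta(d)$ therefore gives
$$(rA)'-r\Big(\frac n2V-\chi\Big)\le nA-\frac{r^2}2A-S_{w+h},$$
which is \eqref{F}. By \eqref{rough}, $F=O(r^n)$ as $r\to0$. Multiply \eqref{F} by $e^{r^2/4}$, integrate from $0$, and use $\Theta'=F/(\omega_nr^{n+1})$ to obtain \eqref{mono}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(a) and (b)]
If $n=2$, then $Rc\ge0$ and Bishop's theorem applies. Let $n\ge3$. For $\tau>0$, to be chosen later, put
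$$\mu(s)=-\int_0^s\omega_nt^n\,G_\tau'(t)\,dt=\frac1{\Gamma(\frac n2+1)}\int_0^{s^2/4\tau}t^{n/2}e^{-t}\,dt .$$
By \eqref{gauss}, $\int_0^\infty\Theta\,d\mu=\int_MG_\tau\,dV\le1$. Hence
\begin{equation}\label{parts}
\mu(r)\Theta(r)\le1+\int_0^r\mu(s)\Theta'(s)\,ds .
\end{equation}
The quotient
$$\frac{\mu(s)}{s^{n+2}G_\tau(s)}=\frac{\omega_n}{2\tau}\int_0^1t^{n+1}e^{\frac{s^2(1-t^2)}{4\tau}}dt$$
increases with $s$, and
$$\int_d^\infty sG_\tau(s)\,e^{\frac{d^2-s^2}4}ds=\frac{2\tau}{1+\tau}G_\tau(d).$$
Insert \eqref{mono} into \eqref{parts}, bound the quotient by its value at $r$, and change the order of integration. With $a=r^2/(4\tau)$, the result is
\begin{equation}\label{main}
\Theta(r)\le\frac1{\mu(r)}+\frac\kappa{1+\tau}\int_MG_\tau\,(w_-+h_-)\,dV,\qquad \kappa=\frac{\Gamma(\frac n2+1)\,e^a}{2a^{\frac n2+1}} .
\end{equation}

By \eqref{elem}, $\int_MG_\tau w_-\,dV\le1/e$. To estimate $h_-$, define $\beta$ by
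$$\beta^{-1}=\max\big\{2\tau,\sqrt{2\tau f(x)}\big\}.$$
Then $0<\beta\le\frac1{2\tau}$ and $\beta^2\tau f(x)\le\frac12$. Since $h_-\le\beta^{-1}e^{-\beta h-1}$, \eqref{tilt} gives $\int_MG_\tau h_-\,dV\le\beta^{-1}e^{-1/2}$. Using $2\sqrt\tau\le1+\tau$, we obtain
\begin{equation}\label{err}
\frac1{1+\tau}\int_MG_\tau\,(w_-+h_-)\,dV\le\max\Big\{\frac2{\sqrt e},\ \frac1e+\sqrt{\frac{f(x)}{2e}}\Big\}.
\end{equation}

Now choose $\tau$ so that $a=\frac n2+1$. Then $\mu(r)\ge\frac12$. Indeed, the substitution $t=ae^z$ turns $t^{a-1}e^{-t}dt$ into a multiple of $e^{a(z-e^z)}dz$, and for $z>0$ this density is smaller at $z$ than at $-z$. Stirling's bound $\Gamma(a)\le\sqrt{2\pi}\,a^{a-\frac12}e^{-a+\frac1{12a}}$ gives
$$\kappa^2\le\frac\pi{2a}e^{\frac1{6a}}\le\frac\pi{n+5/3}\le\frac{3\pi}{14}<\frac e4 .$$
Thus $2\kappa/\sqrt e<1$, $\kappa/e<\frac13$ and $\kappa/\sqrt{2e}<\frac4{5\sqrt n}$. By \eqref{main} and \eqref{err},
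$$\Theta(r)\le\max\Big\{3,\ \frac73+\frac45\sqrt{\frac{f(x)}n}\Big\}.$$
This implies (a), and together with \eqref{cheb} it implies (b).
\end{proof}

For the averaged inequality we use \eqref{fx} as well, and the terms containing $h$ cancel.

\begin{proof}[Proof of Theorem \ref{B}(c)]
A bar denotes the average over $x$ with respect to $\nu$. By \eqref{elem}, \eqref{rough} and \eqref{cheb},
$$\int_{B_x(r)}(1+|w|+|h|+R)\,dV\le C(n,r)(1+f(x)),$$
and the right side is $\nu$-integrable. This justifies the uses of Fubini's theorem below.

For fixed $y$, test \eqref{fx} against $\eta(d)\,d\nu(x)$, where $0\le\eta\in C_c^\infty(0,\infty)$. This gives
$$-\int_M\eta'(d)\,d(x,y)\,d\nu(x)\le\int_M\eta(d)(n-w+h)\,d\nu(x).$$
Integrating in $y$, we get $\bar F'\le-\bar S_{w-h}$. Adding the average of \eqref{F} yields
\begin{equation}\label{avg}
2\bar F'+\frac r2\bar F\le-2\bar S_w-r\bar\chi .
\end{equation}

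Let $A_0=n\omega_nr^{n-1}$, and put
$$m=\frac{\bar A}{A_0}-1,\qquad\sigma(r)=\frac{\bar V(r)}{\omega_nr^n}-1=\frac n{r^n}\int_0^rs^{n-1}m(s)\,ds .$$
Then $\bar F=rA_0(m-\sigma)$ and $\bar F'=rA_0m'$, while $\bar S_w\ge A_0m$ by \eqref{elem}. So \eqref{avg} implies
$$\big(re^{r^2/8}m\big)'\le e^{r^2/8}\Big(\frac{r^2}4\sigma-\frac{r\bar\chi}{2A_0}\Big).$$
Since $m\ge-1$ and $\sigma$ is bounded by \eqref{cheb}, $m$ is bounded along some sequence of its Lebesgue points tending to $0$. Integrating from these points, we obtain for almost every $r$
\begin{equation}\label{m}
m(r)\le\frac1r\int_0^re^{\frac{s^2-r^2}8}\Big(\frac{s^2}4\sigma(s)-\frac{s\bar\chi(s)}{2A_0(s)}\Big)ds .
\end{equation}

Fix $r_1>0$ and let $\sigma_1=\sup_{(0,r_1]}\sigma_+$. By \eqref{m}, $m\le(1-e^{-r_1^2/8})\sigma_1$ almost everywhere on $(0,r_1]$. Since $\sigma$ is an average of $m$, it follows that $\sigma_1\le(1-e^{-r_1^2/8})\sigma_1$, so $\sigma_1=0$. Thus $\sigma\le0$, which is the required inequality.

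If the shrinker is not Gaussian, then $R\not\equiv0$, so $\bar\chi(s)>0$ for all $s>0$. In that case \eqref{m} gives $m<0$ almost everywhere, and $\sigma<0$.
\end{proof}

\section{The Gaussian volume of complete Ricci flows}

In this section we prove Theorem \ref{C} and Corollary \ref{D}. The Gaussian integral is no longer known in advance to be finite, so we truncate it in both variables.

Let $g(t)$, $0\le t\le T$, be a complete Ricci flow, and fix $o\in M$. For $t$ near $t_0$, the metric $g(t)$ is uniformly close to $g(t_0)$ on the compact $g(t_0)$-ball of radius $2\rho$ about $o$. Hence that ball contains the closed $g(t)$-ball of radius $\rho$. It follows that $d_t(x,y)$ is locally Lipschitz in $(x,y,t)$, and that the sets $\{(x,t):d_t(o,x)\le\rho\}$ are compact.

Following Bamler \cite{Ba}, we consider the operator $\Box=\partial_t-\Delta^x-\Delta^y$ on $M\times M$. He proved that $\Box d^2\ge-\frac{\pi^2}2(n-1)-4$. We need a different estimate, which is an equality on $\mathbb R^n$.

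\begin{lemma}\label{box}
Away from the cut locus, $\Box D\ge2w-2n$. Moreover, there is a constant $K>0$ such that $\psi(x,t)=\sqrt{1+d_t^2(o,x)}$ satisfies $|\nabla\psi|\le1$ and $(\partial_t-\Delta)\psi\ge-K$ away from the cut locus of $o$.
\end{lemma}

\begin{proof}
We have $\partial_tD=-d\int_0^dRc(\dot\gamma,\dot\gamma)\,ds$, so the first claim is the sum of \eqref{cy} and \eqref{cx}.

Choose $K_0$ with $|Rc|\le(n-1)K_0$ on the compact set $\{d_t(o,x)\le1\}$. Perelman's Lemma 8.3(a) in \cite{P} states that then
$$(\partial_t-\Delta)\,d_t(o,\cdot)\ge-(n-1)\Big(\frac23K_0+1\Big)$$
outside this set. Inside it, the usual Laplacian comparison gives the lower bound $-C/d_t(o,\cdot)$. The claims about $\psi$ follow from the chain rule.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By moving the initial time forward, we may assume that the given scale is $2T$. Fix $\delta,\varepsilon\in(0,1)$. For $0<t\le T$ let $\tau=2(1-\delta)t$, and put
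$$\ell=\frac{d_t^2(x,y)}{4\tau}+\delta\psi(x,t),\qquad u=e^{-\ell},\qquad H=(4\pi\tau)^{-\frac n2}(u-\varepsilon)_+ .$$
The function $H$ is locally Lipschitz, and it vanishes for $(x,y)$ outside a compact set independent of $t$. For fixed $t$ it is locally semiconvex, because $\ell$ is locally semiconcave. Hence its distributional Laplacian on $M\times M$ is bounded below by the one computed almost everywhere.

By Lemma \ref{box}, we have almost everywhere
$$\Box\ell\ge\frac{w-n}\tau-\frac{(1-\delta)d^2}{2\tau^2}-\delta K,\qquad|\nabla^x\ell|^2+|\nabla^y\ell|^2\ge\frac{d^2}{2\tau^2}-\frac{\delta d}\tau .$$
The sum of the two left sides is $-u^{-1}\Box u$. Therefore
$$\Box u\le u\Big(\frac{n-w}\tau+\delta\Big(K+\frac12\Big)\Big).$$
Put $C=n+(2K+1)T$. Almost everywhere on $\{u>\varepsilon\}$,
\begin{equation}\label{H}
(4\pi\tau)^{\frac n2}(\tau\Box H+H)\le u\Big(1+C\delta+\frac{n\varepsilon}u-w\Big)\le e^{C\delta}(u+e^n\varepsilon)\,e^{-w} .
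\end{equation}
The last step uses $1+z\le e^z$, and then $e^{nz}\le1+e^nz$ for $0\le z\le1$. Almost everywhere on $\{u\le\varepsilon\}$ the left side of \eqref{H} vanishes.

Let $Y(x,t)=\int_MH\,dV_t(y)$. We integrate \eqref{H} in $y$. The term $\Delta^yH$ drops out, and $\partial_tdV_t=-R\,dV_t\le0$. On the right side $e^{-w}dV_t=dv$ and $u\le e^{-|v|^2/4\tau}$, and $|v|^2<4\tau\log(1/\varepsilon)$ on $\{u>\varepsilon\}$. We conclude that, in the weak sense,
\begin{equation}\label{Y}
\tau(\partial_t-\Delta)Y\le Y_0-Y,\qquad Y_0=e^{C\delta}\Big(1+e^n\omega_n\,\varepsilon\Big(\frac1\pi\log\frac1\varepsilon\Big)^{n/2}\Big)>1 .
\end{equation}

As $t\to0$, $w$ tends to $0$ uniformly on the support of $H$. Hence $Y<Y_0$ on $M$ for all small $t$. Testing \eqref{Y} against the compactly supported function $(Y-Y_0)_+$ and using $R\ge0$ again, we get
$$\frac d{dt}\int_M(Y-Y_0)_+^2\,dV_t\le0 .$$
So $Y(x,T)\le Y_0$ for all $x$. The constant $C$ depends on neither $\varepsilon$ nor $\delta$. Let $\varepsilon\to0$ and then $\delta\to0$. Fatou's lemma gives \eqref{gauss} for $g(T)$ at the scale $2T$.
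\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
A complete ancient flow has $R\ge0$ by Lemma \ref{known}, so Theorem \ref{C} applies on arbitrarily long time intervals. This gives \eqref{gauss} for all $\tau$, and the volume bound follows as in \eqref{cheb}. On a complete gradient steady soliton, $Rc+\nabla^2f=0$, the vector field $\nabla f$ is complete by a theorem of Z.-H.~Zhang \cite{Zz}. The pullbacks of $g$ by its flow form a complete Ricci flow defined for all times.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} R. H. Bamler, {\it Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.

\bibitem{CZ} H.-D. Cao and D. Zhou, {\it On complete gradient shrinking Ricci solitons}, J. Differential Geom. {\bf 85} (2010), 175--185.

\bibitem{CMZ} P.-Y. Chan, Z. Ma and Y. Zhang, {\it Volume growth estimates of gradient Ricci solitons}, arXiv:2202.13302.

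\bibitem{Ch} B.-L. Chen, {\it Strong uniqueness of the Ricci flow}, J. Differential Geom. {\bf 82} (2009), 363--382.

\bibitem{CW} X. Chen and B. Wang, {\it On the conditions to extend Ricci flow (III)}, arXiv:1107.5110.

\bibitem{CRZ} X. Cheng, E. Ribeiro Jr. and D. Zhou, {\it Volume growth estimates for Ricci solitons and quasi-Einstein manifolds}, arXiv:2004.14426.

\bibitem{FHS} M. Flaim, E. Hupp and K.-T. Sturm, {\it Gaussian volume functional, integral scalar curvature, and minimal super-Ricci flows}, arXiv:2603.18942.

\bibitem{Ha} R. S. Hamilton, {\it The formation of singularities in the Ricci flow}, Surveys in Differential Geometry, Vol. II, International Press, 1995, 7--136.

\bibitem{HM} R. Haslhofer and R. M\"uller, {\it A compactness theorem for complete Ricci shrinkers}, Geom. Funct. Anal. {\bf 21} (2011), 1091--1116.

\bibitem{LW} Y. Li and B. Wang, {\it Heat kernel on Ricci shrinkers (II)}, arXiv:2301.08430.

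\bibitem{Mu} O. Munteanu, {\it The volume growth of complete gradient shrinking Ricci solitons}, arXiv:0904.0798.

\bibitem{MS} O. Munteanu and N. Sesum, {\it On gradient Ricci solitons}, J. Geom. Anal. {\bf 23} (2013), 539--561.

\bibitem{MW} O. Munteanu and J. Wang, {\it Geometry of manifolds with densities}, Adv. Math. {\bf 259} (2014), 269--305.

\bibitem{P} G. Perelman, {\it The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{PRS} S. Pigola, M. Rimoldi and A. G. Setti, {\it Remarks on non-compact gradient Ricci solitons}, Math. Z. {\bf 268} (2011), 777--790.

\bibitem{WW} J. Wang and Y. Wang, {\it Rigidity and $\varepsilon$-regularity theorems of Ricci shrinkers}, arXiv:2308.06560.

\bibitem{Zq} Q. S. Zhang, {\it Bounds on volume growth of geodesic balls under Ricci flow}, arXiv:1107.4262.

\bibitem{Zz} Z.-H. Zhang, {\it On the completeness of gradient Ricci solitons}, Proc. Amer. Math. Soc. {\bf 137} (2009), 2755--2759.

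\end{thebibliography}

\end{document}
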